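# Elastic scattering loss from colliding Bose condensates in the exact many body dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the loss of atoms from two colliding Bose condensates from the many body Schrödinger equation, with error bounds. The condensates counter-propagate along a periodic direction in the Gross Pitaevskii limit, and a finite fraction of their atoms is scattered. For monotone repulsive potentials of any strength we prove that the first order cumulant approach is asymptotically exact. The exact state differs from the corresponding Gaussian state by a bounded number of quasi particles, up to a vanishing error in norm. The condensates obey coupled Gross Pitaevskii equations containing the full complex scattering amplitude, and the lost atoms form a halo governed by the exact differential cross section.

## I. Introduction

When two condensates cross at a speed well above the speed of sound, binary collisions transfer atoms from both of them into a spherical halo [1,2]. The Gross Pitaevskii equation conserves the number of condensed atoms and cannot describe this process. Band et al. [3] therefore added an imaginary part to the coupling constant. Köhler and Burnett [4] truncated the hierarchy of non commutative cumulants and obtained a non Markovian nonlinear Schrödinger equation, whose Markov limit contains this loss term. Their approach was later supplemented with a formula for the non condensed fraction [5] and applied to resonant collisions [6]. The halo has also been studied by Bogoliubov and stochastic methods [7]. None of these treatments bounds the difference between the loss equations and the exact dynamics.

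Error bounds are known for the ordinary Gross Pitaevskii equation. Its derivations [8–10] have been refined to the optimal rate of condensation [11] and to an approximation of the state in norm [12]. These results concern a gas that stays completely condensed, at momenta far below the inverse range of the potential. They rely on the small energy of the non condensed atoms. A halo contains a finite fraction of both the atoms and the collision energy, so these methods do not apply to it.

In this article we show that the equations of Refs. [3,4], with the full scattering amplitude, follow from the Schrödinger equation even when the loss is macroscopic. To our knowledge this is the first such proof. We remove the condensate and the pairs by a unitary transformation, as in Refs. [10,13], and truncate the number of remaining fluctuations, as in Ref. [14]. Energy estimates are replaced by bounds on the time that fluctuations spend in contact. These bounds build on the smoothing methods of Refs. [15–17], and on the use of additional particles to raise the dimension in a Morawetz estimate [18]. Irreversibility comes from an observable that counts future collisions, in the spirit of Glimm's interaction functional [19].

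The next section defines the system and states the result. Sections III–VI contain the proof.

## II. Evolution equations for colliding condensates

We use units with $\hbar=2m=1$. Positions are $x=(y,z)$, where $y\in\mathbb R^2$ and $z$ has period $1/\varepsilon$. The wave number $k>0$ is fixed, and $\varepsilon\to0$ through values with $k/\varepsilon\in2\pi\mathbb Z$. The Hamiltonian is

$$H=K+\frac12\int dx\,dx'\,\psi^\dagger(x)\psi^\dagger(x')V(x-x')\psi(x')\psi(x),\tag{1}$$

where $K$ is the sum of $h=-\Delta-k^2$ over all atoms. The potential $V\ge0$ is radial, non increasing, continuously differentiable and of finite range. It does not depend on $\varepsilon$. We write $v=V^{1/2}$.

Let $R(\lambda)$ denote convolution with $e^{i\lambda|r|}/8\pi|r|$ in $\mathbb R^3$. The scattering states and the scattering amplitude are defined by

$$\phi_q=e^{iqz}-R(|q|)V\phi_q,\qquad f(\vartheta)=-\frac1{8\pi}\int dr\,e^{-ik\mathbf n\cdot r}V\phi_k ,\tag{2}$$

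where the unit vector $\mathbf n$ has polar angle $\vartheta$. The scattering length is $a_0=\int V\phi_0/8\pi$, and $f_s(\vartheta)=f(\vartheta)+f(\pi-\vartheta)$.

In the variables $(Y,Z)=\varepsilon x$ and $\bar t=\varepsilon^2t$ the envelope equations of Ref. [4] read

$$i\Big(\partial_{\bar t}\pm\frac{2k}{\varepsilon}\partial_Z\Big)u_\pm=\Big[-\Delta+8\pi a_0|u_\pm|^2-8\pi f_s(0)|u_\mp|^2\Big]u_\pm .\tag{3}$$

The two condensate components are

$$\Psi_\pm(x,t)=\varepsilon e^{\pm ikz}u_\pm(\varepsilon x,\varepsilon^2t).\tag{4}$$

The initial envelopes are fixed smooth functions that decay rapidly in $Y$ together with their derivatives. The number of atoms $N$ is then of order $1/\varepsilon$, and the size of the cloud is of order $Na_0$. This is the Gross Pitaevskii limit. The condensates pass through one another of order $N$ times per unit of $\bar t$.

Let $T$ be any time such that $|u_\pm|$ is bounded on $[0,T]$ uniformly in $\varepsilon$, and put $t_*=T/\varepsilon^2$. Such a $T>0$ always exists, because the transport term drops out of the usual Sobolev energy estimates. The same estimates bound all Schwartz seminorms of $u_\pm$, uniformly in $\varepsilon$, on a slightly larger time interval.

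The first order cumulant equations [4] are

$$\begin{aligned}
i\partial_t\Psi^{(1)}(x)&=h\Psi^{(1)}(x)+\int dx'\,V(x-x')\big[\Phi^{(1)}(x,x')+\Psi^{(1)}(x)\Psi^{(1)}(x')\big]\Psi^{(1)*}(x'),\\
i\partial_t\Phi^{(1)}&=(K+V)\Phi^{(1)}+V\,\Psi^{(1)}\otimes\Psi^{(1)},
\end{aligned}\tag{5}$$

with $\Psi^{(1)}(0)=\Psi_+(0)+\Psi_-(0)$ and $\Phi^{(1)}(0)=0$. Eliminating the pair function $\Phi^{(1)}$ gives the non Markovian nonlinear Schrödinger equation.

To a wave function and a symmetric pair function we associate the unitary operator

$$U(\Psi,\Phi)=\exp\Big(\int\Psi\psi^\dagger-{\rm h.c.}\Big)\exp\Big(\frac12\iint\Phi\,\psi^\dagger\psi^\dagger-{\rm h.c.}\Big).\tag{6}$$

As in Ref. [4] the gas starts in a coherent state, so the exact state is $\Xi(t)=e^{-iHt}U(\Psi^{(1)}(0),0)|0\rangle$. Its condensate wave function is $\langle\psi\rangle_t$. Its non condensed density matrix is the cumulant $\Gamma(x,x',t)=\langle\psi^\dagger(x')\psi(x)\rangle_t^c$. The number operator is denoted by $\mathcal N$.

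**Main result.** *There are constants $c>0$ and $C$ such that, for all small $\varepsilon$, Eq. (5) has a solution on $[0,t_*]$ and the following statements hold on that interval. There is a normalized vector $\xi(t)$ with*

$$\big\|\Xi(t)-U(\Psi^{(1)},\Phi^{(1)})\xi(t)\big\|\le C\varepsilon^c,\qquad\|\mathcal N\xi(t)\|\le C.\tag{7}$$

*The Markov limit holds in the form*

$$\|\Psi^{(1)}-\Psi_+-\Psi_-\|\le C\varepsilon^c.\tag{8}$$

*The exact cumulants satisfy*

$$\varepsilon^{1/2}\|\langle\psi\rangle_t-\Psi^{(1)}\|+\varepsilon\,{\rm Tr}\big|\Gamma-\Phi^{(1)}\Phi^{(1)\dagger}\big|\le C\varepsilon^c.\tag{9}$$

*For every bounded continuous function $J$ of the momentum, uniformly in $t$,*

$$\varepsilon\,{\rm Tr}(J\Gamma)-4k\int d\mathbf n\,J(k\mathbf n)|f_s(\vartheta)|^2\int_0^{\varepsilon^2t}d\bar t\int dY dZ\,|u_+u_-|^2\longrightarrow0.\tag{10}$$

The left hand side of Eq. (9) is a relative error. For small $\bar t$ the overlap integral in Eq. (10) equals $\bar t\int dY\,n_+n_-+O(\bar t^{\,2}+\varepsilon)$, where $n_\pm=\int dZ\,|u_\pm(0)|^2$. A finite fraction of the atoms is therefore lost whenever the transverse profiles overlap and $f_s\not\equiv0$.

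The proof uses an auxiliary particle number $M=\lfloor\varepsilon^{-\gamma}\rfloor$, with a small $\gamma>0$ fixed at the end. Constants $C$ are independent of $\varepsilon$. The notation $a\lesssim b$ means $a\le CM^{C_0}b$ with an absolute exponent $C_0$, independent of $\gamma$. In particular $\log(1/\varepsilon)\lesssim1$.

For a kernel, $\|\cdot\|$ is the $L^2$ norm and $\|\cdot\|_{\rm op}$ the operator norm, and $\Phi_x=\Phi(x,\cdot)$. The subscripts $L^p$ and $H^s$ refer to the time variable. We put $\langle y\rangle=(1+|y|^2)^{1/2}$ and $\varphi(x)=\langle\varepsilon y\rangle^{-2}$. Numerical subscripts on one and two body operators label atoms.

## III. Few body collisions

Fix a smooth even function $\theta=\theta_\perp(y)\theta_\parallel(z)$ of compact support, with $0\le\theta\le1$ and $\theta=1$ near the support of $V$. Complex energies are written $\zeta=E+i\eta$. We use two standard facts. In two dimensions [20],

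$$\|\theta_\perp(-2\Delta_y-\zeta)^{-1}\theta_\perp\|\le C|E|^{-1/2}\qquad(|E|\ge1).\tag{11}$$

In three dimensions, $1+vR(\lambda)v$ has a uniformly bounded inverse for ${\rm Im}\,\lambda\ge0$. This holds because a non negative potential of finite range has no eigenvalue and no zero energy resonance [21].

### A. Two atoms

Let $d(t)=\sup_a\|\theta(\cdot-a)e^{it\Delta}\theta\|$ on the cylinder. The transverse propagator contributes a factor $C\langle t\rangle^{-1}$.

To bound the square of the longitudinal factor $d_\parallel$, expand $\theta_\parallel^2(\cdot-a)$ in plane waves $e^{iqz}$, $q\in2\pi\varepsilon\mathbb Z$. The coefficients are at most $C\varepsilon\langle q\rangle^{-2}$. Free evolution turns $e^{iqz}$ into a phase factor times a translation by $2tq$. Between two factors $\theta_\parallel$ this vanishes unless $2tq$ is within a bounded distance of $\mathbb Z/\varepsilon$. That occurs during a fraction at most $\min(1,C/t|q|+C\varepsilon)$ of $[0,t]$.

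The mean of $d_\parallel^2$ over $[0,t]$ is thus at most $C[t^{-1}\log(2+t)+\varepsilon]$. Summation over dyadic intervals gives

$$\int_\sigma^\infty dt\,e^{-\varepsilon^2t/4}d(t)\le C\big(\langle\sigma\rangle^{-1/3}+\varepsilon^{1/3}\big).\tag{12}$$

Fixing the total momentum in the first case, and the positions $x_2,x_3$ in the second [16], yields

$$\|\theta_{12}e^{-it(h_1+h_2)}\theta_{12}\|\le d(2t),\qquad\|\theta_{12}e^{-it(h_1+h_2)}\theta_{13}\|\le d(t).\tag{13}$$

At fixed total momentum the free two body Green's function $R_{\rm cyl}(\lambda)$, at relative energy $2\lambda^2$, is the sum of the periodic images of $R(\lambda)$ with phase factors. If ${\rm Im}\,2\lambda^2\ge\varepsilon^2$ then ${\rm Im}\,\lambda\ge\varepsilon^2/4|\lambda|$. Summing the images gives

$$\|\theta[R_{\rm cyl}(\lambda)-R(\lambda)]\theta\|\le C\varepsilon\log(2+|\lambda|/\varepsilon).\tag{14}$$

Hence $1+vR_{\rm cyl}v$ is uniformly invertible for $|\lambda|\le\varepsilon^{-2}$.

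For larger $|\lambda|$, decompose into longitudinal modes. Those with transverse energy of modulus above $1/\varepsilon$ contribute $O(\varepsilon^{1/2})$ to $\theta R_{\rm cyl}\theta$, by Eq. (11) and orthogonality. A bounded number of modes remains, and each contributes $O(\varepsilon\log\varepsilon^{-1})$. Therefore

$$\|\theta(K+V-\zeta)^{-1}\theta\|\le C\qquad(\eta\ge\varepsilon^2).\tag{15}$$

By Kato's theory [15], solutions of $i\partial_t\chi=(K+V)\chi+vg$ on intervals of length $O(\varepsilon^{-2})$ then satisfy

$$\|\chi\|_{L^\infty}+\|v\chi\|_{L^2}\le C(\|\chi(0)\|+\|g\|_{L^2}).\tag{16}$$

Equations (15) and (16) also hold with $K$ in place of $K+V$.

We shall also use the elementary inequality

$$\frac1{|e+i\eta|}\le C+C\sum_{j\ge0,\ 2^j\eta\le1}\frac{2^j\eta}{e^2+4^j\eta^2}\qquad(e\in\mathbb R).\tag{17}$$

It converts a bound on the imaginary part of a Green's function into a bound on its modulus, at the cost of a logarithm.

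### B. Several atoms

Let $H_n$ be the Hamiltonian of $n\le4M$ atoms, with no symmetry imposed. We show that, for any two pairs,

$$\|v_{ij}(H_n-\zeta)^{-1}v_{lm}\|\lesssim\langle E\rangle^{1/2}\qquad(\eta\ge\varepsilon^2).\tag{18}$$

The constant $-nk^2$ may be dropped from $H_n$, and the case $\eta>1$ is trivial. For $E_0\ge1$ let $\kappa_n$ be the supremum of the left hand side over all pairs, $E\le E_0$ and $\eta\ge\varepsilon^2$, with $\kappa_0=\kappa_1=0$. Put

$$\chi=(H_n-\zeta)^{-1}v_{lm}g,\qquad\|g\|=1,\qquad\mathcal X=\max_{i<j}\|\theta_{ij}\chi\|.$$

Testing the equation for $\chi$ against $\chi$ gives $\eta\|\chi\|^2\le C\mathcal X$ and $\|\nabla\chi\|^2\le E_0\|\chi\|^2+C\mathcal X$. Next test it against $\tilde\theta_{lm}^2\chi$, where the cutoff $\tilde\theta$ equals one on the support of $V$ and is supported where $\theta=1$. This gives $\|v_{lm}\nabla\chi\|\le CE_0^{1/2}(\mathcal X+1)$.

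We first bound three body encounters. Define

$$\omega_{123}=\Big(1+\tfrac13\sum_{1\le i<j\le3}|y_i-y_j|^2\Big)^{1/2},$$

and let $\Omega$ be the sum of these functions over all triples. Each $\omega$ has the form $\langle\rho\rangle$ in a four dimensional relative coordinate $\rho$. Hence

$$-\Delta^2\omega=3\omega^{-3}+6\omega^{-5}+15\omega^{-7}.$$

Integration by parts gives

$${\rm Re}\langle(2\nabla\Omega\cdot\nabla+\Delta\Omega)\chi,H_n\chi\rangle=2\langle\nabla\chi,\Omega''\nabla\chi\rangle-\tfrac12\langle\chi,(\Delta^2\Omega)\chi\rangle-\sum_{i<j}\langle\chi,(\nabla\Omega\cdot\nabla V_{ij})\chi\rangle .$$

The function $\Omega$ is convex and symmetric, so $(y_i-y_j)\cdot(\nabla_i-\nabla_j)\Omega\ge0$. Since $V$ is non increasing, all three contributions are non negative. On the left we insert $H_n\chi=\zeta\chi+v_{lm}g$. The term with $E$ drops out, and the preceding bounds give

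$$\mathcal Y^2:=\max_{\rm triples}\|\omega^{-3/2}\chi\|^2\le Cn^3E_0^{1/2}(\mathcal X+1).\tag{19}$$

We now bound $\theta_{12}\chi$. Let $G'(\zeta)$ be the Green's function with all interactions of atoms 1 and 2 removed. The resolvent identity and Eq. (15) give

$$\|\theta_{12}\chi\|\le C\Big\|\theta_{12}G'(\zeta)\Big[v_{lm}g-\sum_{j\ge3}(V_{1j}+V_{2j})\chi\Big]\Big\|.\tag{20}$$

The evolution of the other atoms commutes with $\theta_{12}$, so Eq. (13) applies to $G'$. The first term is therefore bounded if the pair $(lm)$ meets $(12)$. Otherwise Eq. (17) bounds it by

$$\big\|\theta_{12}|G'|^{1/2}\big\|\,\big\||G'|^{1/2}v_{lm}\big\|\le C\log(1/\varepsilon)(1+\kappa_{n-2})^{1/2}.$$

In each remaining term we replace $G'(\zeta)$ by $G'(\zeta+i/\tau)$, with $\tau\ge1$. This multiplies the propagator by $e^{-t/\tau}$. By Eqs. (12) and (13) the error is at most $C(\tau^{-1/3}+\varepsilon^{1/3})\mathcal X$.

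The part of $V_{13}\chi$ with $|y_1-y_2|\le\tau^5$ has norm at most $C\tau^{15/2}\mathcal Y$, and so contributes at most $C\tau^9\mathcal Y$. For the other part we use the spectral theorem in all variables except $y=y_1-y_2$, together with

$$\|\theta_\perp G\,1_{|y|>\tau^5}\|\le C\tau^{-1/2},\qquad G=(-2\Delta_y-e-i\eta')^{-1},\quad e\in\mathbb R,\quad \tau^{-1}\le\eta'\le2.\tag{21}$$

For $|e|\ge\tau^4$, Eq. (21) follows from $\|\theta_\perp G\|^2\le\tau\|\theta_\perp G\theta_\perp\|$ and Eq. (11). For $|e|\le\tau^4$, commuting $y$ through $G$ gives $\|\theta_\perp Gy\|\le C\tau^4$, which also implies it.

Collecting terms,

$$\mathcal X\le C\log(1/\varepsilon)(1+\kappa_{n-2})^{1/2}+Cn(\tau^{-1/3}+\varepsilon^{1/3})\mathcal X+Cn\tau^9\mathcal Y .$$

Take $\tau$ to be a large multiple of $n^3$, and $\gamma<1/4$. The middle term can then be absorbed, and Eq. (19) gives $\kappa_n\lesssim E_0^{1/2}+\kappa_{n-2}^{1/2}$. Maximizing over $n$ proves Eq. (18).

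## IV. First order approach

### A. Markov limit

We construct an explicit approximate solution of Eq. (5). Let $r=x-x'$ and $X=x-r/2$. For signs $\mu,\nu$ put $q=(\mu-\nu)k/2$. Let $\chi_0$ be a smooth step that rises from zero at $-1$ to one at $0$. Define

$$F=\chi_0(\varepsilon Mt)\,v(r)\sum_{\mu\nu}(\Psi_\mu\Psi_\nu)(X,t)\,\phi_q(r),\qquad S=vF,\qquad\Phi(t)=-i\int_{-\infty}^tdt'\,e^{-iK(t-t')}S(t'),\tag{22}$$

and

$$\Psi=\Psi_++\Psi_--\frac{g_3}{8k^2}\big(\Psi_+^2\Psi_-^*+\Psi_-^2\Psi_+^*\big),\qquad g_3=\int dr\,V\phi_0e^{2ikr_z}.\tag{23}$$

On $[0,t_*]$ the failure of Eq. (5) is measured by

$$\varrho=(h-i\partial_t)\Psi+\int dx'\,S(\cdot,x')\Psi^*(x'),\qquad D=v(\Phi+\Psi\otimes\Psi)-F.\tag{24}$$

In the integral defining $\varrho$, evaluate all envelopes at $x$. The error is $O(\varepsilon^4\varphi)$. By Eq. (2), the terms proportional to $e^{\pm ikz}$ are exactly the nonlinear terms of Eq. (3). Those proportional to $e^{\pm3ikz}$ are cancelled by the correction in Eq. (23). Thus

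$$|\varrho|+|\dot\varrho|\le C\varepsilon^4\varphi .\tag{25}$$

To estimate $\Phi$, expand $\Psi_\mu$ in longitudinal modes $\kappa=\mu k+2\pi\varepsilon m$ and factor out their free phases $e^{-i(\kappa^2-k^2)t}$. This removes the transport term of Eq. (3). The source $S$ becomes a sum of elementary terms

$$\varepsilon^2e^{i(\kappa+\kappa')X_z-i(\kappa^2+\kappa'^2-2k^2)t}\,\alpha(\varepsilon X_\perp,t)\,(V\phi_q)(r).\tag{26}$$

We cut $\alpha$ off smoothly after $t_*$, over a time of order $\varepsilon^{-2}$. In every Schwartz seminorm, the supremum and the total variation of $\alpha$ in $t$ are then bounded uniformly in $\varepsilon$. These bounds decrease faster than any power of the mode indices $m,m'$, so it suffices to treat one elementary term.

The function $\dot S/\varepsilon M$ has the same properties. Consequently, every bound on $\Phi$ below that is linear in the source holds for $\dot\Phi$ with an additional factor $C\varepsilon M$.

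Near the diagonal the pair function is a sum of outgoing scattered waves:

$$\Big\|\theta(r)\Big[\Phi+\sum_{\mu\nu}(\Psi_\mu\Psi_\nu)(X)\,R(|q|)V\phi_q\Big]\Big\|_{L^2(0,t_*)}\le C\varepsilon^{1/2}\log(1/\varepsilon).\tag{27}$$

To prove this, multiply by $e^{-\varepsilon^2t}$ and Fourier transform in $t$ and $X_\perp$. Let $E$ and $P_\perp$ be the frequency and momentum carried by $\alpha$. The source is mapped to $\Phi$ by $-R_{\rm cyl}(\lambda)$, where

$$2\lambda^2=\tfrac12(\kappa-\kappa')^2+E-\tfrac12P_\perp^2+i\varepsilon^2 .$$

It follows that $|\lambda-|q||\le C[\,|E|^{1/2}+|P_\perp|+\varepsilon(1+|m|+|m'|)]$. The explicit kernel gives $\|\theta[R(\lambda)-R(|q|)]\theta\|\le C\min(1,|\lambda-|q||)$, and Eq. (14) controls the images.

The transform of $e^{-\varepsilon^2t}\alpha$ decays rapidly in $P_\perp/\varepsilon$. By bounded variation it is $O(1/(|E|+\varepsilon^2))$. Since $\|S(t)\|^2=O(\varepsilon)$, the squared error is at most

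$$C\varepsilon\int dE\,\frac{\min(1,|E|)+\varepsilon^2\log^2(\langle E\rangle/\varepsilon)}{(|E|+\varepsilon^2)^2}\le C\varepsilon\log^2(1/\varepsilon).$$

This proves Eq. (27).

On the support of $v$ we have $\Psi(x)\Psi(x')=\sum_{\mu\nu}(\Psi_\mu\Psi_\nu)(X)e^{iqr_z}+O(\varepsilon^3\varphi)$. The time derivative of the error is $O(\varepsilon^4\varphi)$. Equations (2) and (27) now give

$$\|D\|_{L^2}\le C\varepsilon^{1/2}\log(1/\varepsilon),\qquad\|\dot D\|_{L^2}\lesssim\varepsilon^{3/2},\qquad\|D\|_{L^\infty}\lesssim\varepsilon .\tag{28}$$

The last bound follows from the first two by the Sobolev inequality in time.

### B. Density of the scattered atoms

The source satisfies $|S|\le C\varepsilon^2V(r)\varphi(x)\varphi(x')$, so $\|S\|_{\rm op}\le C\varepsilon^2$. Equations (16) and (22) give

$$\|\Phi\|_{\rm op}\le C,\qquad\|\Phi\|\le C\varepsilon^{-1/2},\qquad\|\Phi(0)\|\le CM^{-1/2}.\tag{29}$$

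Although $\Phi$ describes of order $N$ atoms, they leave the cloud quickly. For all $\sigma\ge0$,

$$\|(e^{-i\sigma h}\Phi)_x\|^2\le C\langle\varepsilon^2\sigma\rangle^C\,\frac{\varepsilon^3}{\langle\varepsilon y\rangle},\tag{30}$$

where $e^{-i\sigma h}$ acts on the first argument.

To prove this, take an elementary term and Fourier transform in the second argument, with momentum $p$. By Galilei invariance the modulus of the result is

$$\varepsilon^2\Big|\int_{-\infty}^tdt'\,e^{i\varpi t'}\big(e^{i\varepsilon^2t''\Delta}W\big)(\varepsilon y+2\varepsilon t''p_\perp)\Big|,\qquad t''=t-t'+\sigma .$$

Here $\varpi=2p_\perp^2+2(p_z-\kappa)(p_z-\kappa')$ and

$$W(Y)=\int dr\,e^{ip\cdot r-i(\kappa+\kappa')r_z/2}\,\alpha(Y-\varepsilon r_\perp/2,t')\,V\phi_q .$$

The function $W$ obeys the same bounds as $\alpha$, uniformly in $p$. We suppress powers of $\langle\varepsilon^2\sigma\rangle$, and put $\Theta=\langle{\rm dist}(\varepsilon y,\mathbb Rp_\perp)\rangle^{-1}$.

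Direct integration bounds the time integral by $C\Theta/(\varepsilon|p_\perp|+\varepsilon^2)$. One integration by parts bounds it by $C\Theta/|\varpi|$. The integral of $\Theta^2$ over the direction of $p_\perp$ is at most $C/\langle\varepsilon y\rangle$.

With $e=-(p_z-\kappa)(p_z-\kappa')$, the remaining radial integral satisfies

$$\int_0^\infty\frac{du}{(\varepsilon\sqrt u+\varepsilon^2+|u-e|)^2}\le
\begin{cases}C/(\varepsilon^2+\varepsilon\sqrt e),&e\ge0,\\ C/(\varepsilon^2+|e|),&e<0.\end{cases}$$

On the momentum lattice $e=(2\pi\varepsilon)^2j(j_0-j)$, where $j$ runs over the integers and $j_0\ge0$ is an integer. Since $\sum_{0<j<j_0}[j(j_0-j)]^{-1/2}\le\pi$, the sum over $j$ is at most $C\varepsilon^{-2}$. Multiplying by $\varepsilon^4$ and by the Plancherel factor $\varepsilon$ gives Eq. (30).

Let $1^b$ be the indicator of $|y-y'|\le b$, with $b\ge1$. We need four further bounds:

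$$\|\varphi\Phi\|\le C,\qquad\int dx\,\|\Phi_x\|^4\lesssim\varepsilon^3,\qquad{\rm Tr}(\Phi\Phi^\dagger)^2\le C,\qquad\|1^b\Phi\|\lesssim b\,\varepsilon^{1/2}.\tag{31}$$

The first follows from Eq. (30). For the second, integrate the square of Eq. (30) over $|y|\le\varepsilon^{-2}$. Outside that region use $\|\Phi_x\|^2\le C\varepsilon^4$ and Eq. (29). For the third, the trace is invariant under free evolution, so its time derivative is at most

$$4|{\rm Tr}\,S\Phi^\dagger\Phi\Phi^\dagger|\le C\varepsilon^2\|\varphi\Phi\|^2 .$$

The fourth follows from Eq. (22) and the transverse dispersive bound $\|1^be^{-itK}\theta\|\le\min(1,Cb/t)$.

### C. Solution of the non Markovian equations

Define $\|g\|_\#=\sup_a\|\theta(\cdot-a)g\|$. Equation (12) and the $TT^\dagger$ argument give $\int_0^{t_*}dt\,\|e^{-ith}g\|_\#^2\le C\|g\|^2$. The Cauchy–Schwarz inequality gives

$$\|v\,g\otimes g'\|\le C\|g\|_\#\|g'\|,\qquad\Big\|\int dx'\,vF'g^*\Big\|\le C\|F'\|\,\|g\|_\#$$

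for any pair function $F'$.

Put $\delta\Psi=\Psi^{(1)}-\Psi$ and $\delta\Phi=\Phi^{(1)}-\Phi$. Equation (5) is equivalent to

$$\begin{aligned}
i\partial_t\delta\Phi&=(K+V)\delta\Phi+vD',\\
i\partial_t\delta\Psi&=h\,\delta\Psi+\varrho+\int dx'\,v\big[(v\,\delta\Phi+D')(\Psi+\delta\Psi)^*+F\,\delta\Psi^*\big],
\end{aligned}$$

where $D'=D+v(\Psi\otimes\delta\Psi+\delta\Psi\otimes\Psi+\delta\Psi\otimes\delta\Psi)$.

Consider an interval of length $\beta^2/\varepsilon^2$ starting at $t_1$, with $\beta\le1$. Let $\mathcal E$ be the sum of $\|\delta\Psi\|_{L^\infty}$, $\|\delta\Phi\|_{L^\infty}$, $\|v\,\delta\Phi\|_{L^2}$ and the $L^2$ norm in time of $\|\delta\Psi\|_\#$. The preceding estimates and Eq. (16) give

$$\mathcal E\le C\big(\|\delta\Psi(t_1)\|+\|\delta\Phi(t_1)\|+\|D\|_{L^2}+\|\varrho\|_{L^1}\big)+C(\beta+\|D\|_{L^2}+\mathcal E+\mathcal E^2)\,\mathcal E .$$

The corresponding Lipschitz estimate holds for differences. For a small fixed $\beta$ the Duhamel map is therefore a contraction on a small ball. A bounded number of such intervals covers $[0,t_*]$. By Eqs. (23), (25), (28) and (29), the solution exists there and

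$$\|\Psi^{(1)}-\Psi\|+\|\Phi^{(1)}-\Phi\|\le CM^{-1/2}.\tag{32}$$

The correction in Eq. (23) has norm $O(\varepsilon^{3/2})$, so Eq. (8) follows.

## V. Dynamic equations for the fluctuations

### A. The generator

Let $U=U(\Psi,\Phi)$. Then $U^\dagger\psi(x)U=\Psi(x)+b_x$, where

$$b_x=\psi(x)+e_x,\qquad e_x=\int dw\,[\mathsf p(x,w)\psi(w)+\mathsf s(x,w)\psi^\dagger(w)],$$

$$\mathsf p=\sum_{j\ge1}\frac{(\Phi\Phi^\dagger)^j}{(2j)!},\qquad\mathsf s=\sum_{j\ge0}\frac{(\Phi\Phi^\dagger)^j\Phi}{(2j+1)!}.$$

Both kernels equal $\Phi$ times a bounded operator. Moreover $|(\mathsf s-\Phi)(x,x')|\le C\|\Phi_x\|\|\Phi_{x'}\|$.

Along a straight line in $(\Psi,\Phi)$, the operator $U^\dagger dU$ is a scalar plus linear and quadratic terms. If the pair functions have bounded operator norms, the kernels of these terms have norm at most $C(\|d\Psi\|+\|d\Phi\|)$. Hence, for a suitable phase $\phi$,

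$$\|e^{i\phi}U(\Psi',\Phi')\xi-U(\Psi,\Phi)\xi\|\le C(\|\Psi'-\Psi\|+\|\Phi'-\Phi\|)\,\|(\mathcal N+1)\xi\|.\tag{33}$$

In particular, $\Xi(0)$ may be replaced by $U(t=0)|0\rangle$ at the cost of a phase and a norm error $CM^{-1/2}$. We study the exact fluctuation vector $\xi^{\rm ex}=U^\dagger e^{-iHt}U(t=0)|0\rangle$.

Introduce the following operators, which map Fock space to Fock space valued functions of $(x,x')$:

$$\begin{aligned}
A&=v\,\psi(x)\psi(x'),\\
B_1&=v\,[\Psi(x)b_{x'}+\Psi(x')b_x],\\
B_2&=v\,[e_x\psi(x')+e_{x'}\psi(x)+e_xe_{x'}+\mathsf s-\Phi]+D .
\end{aligned}\tag{34}$$

With $B=B_1+B_2$ we have $U^\dagger AU=F+A+B$. Also $H=K+\frac12A^\dagger A$.

Put $\mathcal S=\frac12\iint S\psi^\dagger\psi^\dagger+{\rm h.c.}$ and $\mathcal S_l=U(0,l\Phi)^\dagger\mathcal S\,U(0,l\Phi)$. Since $i\dot\Phi=K\Phi+S$, conjugating $K-i\partial_t$ with $U(0,\Phi)$ adds $-\int_0^1dl\,\mathcal S_l$. The same equation shows that $K\Phi$ is square integrable, which justifies the differentiation.

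The interaction terms that contain $F$ give $\mathcal S_1$, a linear term and a scalar. We absorb all scalars in the phase of $\xi^{\rm ex}$. The result is $i\partial_t\xi^{\rm ex}=\mathcal L\xi^{\rm ex}$, with

$$\begin{aligned}
\mathcal L&=H+\tfrac12(A^\dagger B+B^\dagger A)+\mathcal Q+\mathcal R,\\
\mathcal Q&=\;:\!\tfrac12B_1^\dagger B_1+\mathcal S_1-\int_0^1dl\,\mathcal S_l\!:\,,\\
\mathcal R&=\tfrac12(B^\dagger B-B_1^\dagger B_1)+\int dx\,(\varrho\, b_x^\dagger+{\rm h.c.}).
\end{aligned}\tag{35}$$

The generator changes the number of quasi particles by at most four, and $B^\dagger A$ does not increase it.

The large term $\mathcal S$ cancels in $\mathcal Q$. What remains is a finite sum of averages over $l$ of two kinds of terms, and their adjoints:

- one body terms with kernel $L\varphi\,\mathsf q\,\varphi L'^\dagger$;
- pair creation terms with kernel $L\varphi\,\mathsf q\,\varphi L'^{\rm T}$, where $L'\ne1$.

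Here $\|\mathsf q\|_{\rm op}\le C\varepsilon^2$, and each of $L,L'$ is $1$ or the kernel $\mathsf p$ or $\mathsf s$ belonging to $l\Phi$. By Eq. (31) the pair kernels have norm at most $C\varepsilon^2$.

Write $B_1=B^++B^-$ for the creation and annihilation parts. For every fixed $m$ it follows that

$$\|B^\pm\xi\|\le C\varepsilon\|(\mathcal N+1)^{1/2}\xi\|,\qquad\pm i[\mathcal Q,(\mathcal N+1)^m]\le C_m\varepsilon^2(\mathcal N+1)^m .\tag{36}$$

These two bounds contain no power of $M$.

On states with at most $4M$ quasi particles we have $\|e_x\|\lesssim\|\Phi_x\|$. Equations (30) and (31) then give $\|B_2-D\|\lesssim\varepsilon^{3/2}$. Together with Eqs. (25), (28) and the bounds on $\dot\Phi$, this yields on those states

$$\begin{gathered}
\|B\|_{L^\infty}+\|\dot B\|_{L^2}\lesssim\varepsilon,\qquad\|\mathcal Q+\mathcal R\|_{L^\infty}\lesssim\varepsilon^2,\\
\|B_2\|_{L^2}+\|\mathcal R\|_{L^1}\lesssim\varepsilon^{1/2},\qquad\|\dot{\mathcal L}\|_{L^1}\lesssim1 .
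\end{gathered}\tag{37}$$

The first bound also holds for $B^\pm$.

Let $\Pi$ project on $\mathcal N\le M$. Define $\xi$ by the unitary evolution $i\dot\xi=\Pi\mathcal L\Pi\xi$ with $\xi(0)=|0\rangle$, and let $\xi_n$ be its $n$ particle component. Differentiating this equation gives

$$\|\dot\xi(t)\|\le\|\mathcal L(0)|0\rangle\|+\|\dot{\mathcal L}\|_{L^1}\lesssim1 .\tag{38}$$

### B. Time spent in contact

The term $A^\dagger B$ is of order $\varepsilon$ and acts for a time of order $\varepsilon^{-2}$. It is controlled by the bounds

$$\|A\tilde\xi\|_{L^2}\lesssim1,\qquad\|A\tilde\xi_n^{\rm ex}\|_{H^{-1/2}}\lesssim1\quad(n\le M+4),\tag{39}$$

which we prove next.

The tilde denotes the following extension to all times. Outside $[0,t_*]$ we freeze the coefficients of $\mathcal L$, and continue $\xi^{\rm ex}$ with the generator truncated at $3M$. We then multiply by a fixed smooth compactly supported function of $\varepsilon^2t$ that equals one on $[0,T]$.

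For $\tilde\xi$ with $n\le M$, and likewise for $\tilde\xi^{\rm ex}$ with $n\le2M$,

$$(i\partial_t-H)\tilde\xi_n=\tfrac12(A^\dagger B\tilde\xi+B^\dagger A\tilde\xi)_n+\mathsf h_n,\qquad\|\mathsf h_n\|_{L^2}\lesssim\varepsilon .$$

Fourier transform in time and add $i\eta$ times the transform of $\tilde\xi_n$ to both sides. Here $\eta=\Lambda^2\varepsilon^2\langle E\rangle^{1/2}$ with $\Lambda\ge1$. For $G=(H-E-i\eta)^{-1}$, Eq. (18) gives

$$\|AGA^\dagger\|\lesssim\langle E\rangle^{1/2},\qquad\|AG\|\le(\|AGA^\dagger\|/\eta)^{1/2}\lesssim1/\Lambda\varepsilon .$$

By Eq. (37), interpolation and duality, $B$ and $B^\dagger$ act on $H^s$ with norm $\lesssim\varepsilon$ for $|s|\le1$. Take $s=0$ for $\xi$ and $s=-1/2$ for $\xi^{\rm ex}$. In both cases $\|\tilde\xi\|_{H^{s+1/2}}\lesssim1/\varepsilon$, by Eq. (38) or by normalization. Hence

$$\|A\tilde\xi_n\|_{H^s}\lesssim\Lambda+\Lambda^{-1}\max_{n\le n'\le n+4}\|A\tilde\xi_{n'}\|_{H^s}.$$

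Choose $\Lambda\lesssim1$ large enough that the coefficient of the maximum is at most $1/2$. For $\xi$, maximize over $n\le M$. For $\xi^{\rm ex}$, iterate up to $n=2M$. The remainder is then $\lesssim2^{-M/5}/\varepsilon$, which is negligible. This proves Eq. (39).

Equation (39) lets us transfer estimates from the free evolution to $\xi$. With $G_0=(K-E-i\varepsilon^2)^{-1}$, define

$$|||O|||=\sup_E\big\|O|G_0|^{1/2}\big\|,\qquad\|\chi\|_\star=\big\||G_0|^{-1/2}\hat\chi\big\|_{L^2},$$

where the hat is the unitary Fourier transform in time. Then $\|O\chi\|_{L^2}\le|||O|||\,\|\chi\|_\star$.

Let $P=e^{\Delta_y/\varepsilon}$. We have $|||1|||\le1/\varepsilon$, and Eq. (17) gives

$$|||\theta_{ij}e^{-i\sigma K}|||\lesssim1,\qquad|||1^b_{ij}|||\lesssim b,\qquad|||\varphi_1(1-P_1)|||\lesssim\varepsilon^{-3/4}.\tag{40}$$

The first bound uses Eq. (15). The second uses $\|1^be^{-itK}1^b\|\le\min(1,Cb^2/t)$. The third uses the rescaled local smoothing estimate [22],

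$$\int dt\,\|\varphi|\nabla_y|^{1/2}e^{it\Delta}g\|^2\le C\varepsilon^{-1}\|g\|^2 .$$

By Eqs. (37) and (39), $(i\partial_t+i\varepsilon^2-K)\tilde\xi=A^\dagger g+\mathsf h$, with $\|g\|_{L^2}\lesssim1$ and $\|\mathsf h\|_{L^2}\lesssim\varepsilon$. Therefore

$$\|\tilde\xi\|_\star\lesssim1 .\tag{41}$$

### C. Absence of incoming pairs

We next show that two fluctuations are rarely on course for a future collision:

$$\|\theta_{12}e^{-i\sigma K}\xi\|^2_{L^2(0,t_*)}\lesssim\sigma^{-1/3}+\varepsilon^{1/8}\qquad(1\le\sigma\le\varepsilon^{-2}).\tag{42}$$

On the two body space put $\theta^{(\sigma)}=\theta e^{-i\sigma K}$ and

$$I=\int_0^\infty dt\,e^{-\varepsilon^2t}\,\theta^{(\sigma+t)\dagger}\theta^{(\sigma+t)} .$$

This operator is non negative and uniformly bounded, by Eqs. (12), (13) and the $TT^\dagger$ argument. It satisfies $i[K,I]=\varepsilon^2I-\theta^{(\sigma)\dagger}\theta^{(\sigma)}$.

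The expectation of $\mathcal I=\sum_{i<j}I_{ij}$ vanishes initially. Integrating the derivative of $e^{-\varepsilon^2t}\langle\xi,\mathcal I\xi\rangle$ gives

$$\|\theta^{(\sigma)}_{12}\xi\|_{L^2}^2\le C\int_0^{t_*}dt\,\big|\langle\xi,[\mathcal L-K,\mathcal I]\xi\rangle\big| .\tag{43}$$

Three estimates control the right hand side. The first concerns a pair $(ij)$ that meets $(12)$. Equations (12), (13), (40) and (41) give

$$\|v_{ij}I_{12}\xi\|_{L^2}\lesssim|||v_{ij}I_{12}|||\lesssim\sigma^{-1/3}+\varepsilon^{1/3}.\tag{44}$$

For the second, insert Eq. (30) in the definition of $I$ and integrate $\theta_{12}^2$ over $x_1$. For any function $\chi$ of the atoms $2,3,\dots$, this gives

$$\|I_{12}\Phi_1\|\le C\varepsilon^{1/2},\qquad\int dw\,\|I_{12}(\Phi_w\otimes\chi)\|^2\le C\varepsilon\|\chi\|^2 .\tag{45}$$

Here $\Phi_1$ is the operator $\Phi$ acting on atom 1. Both bounds persist if $\Phi$ is multiplied on the right by a bounded operator.

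The third estimate is

$$\|\varphi_1I_{12}\xi\|_{L^2}\lesssim\varepsilon^{-7/8}.\tag{46}$$

To prove it, apply $I_{12}$ to the equation preceding Eq. (41). We have $|||v_{ij}I_{12}|||\lesssim1$ for all pairs, by Eq. (44) or because the operators commute. With the formula for $[K,I]$ this gives $\|I_{12}\tilde\xi\|_\star\lesssim1$. By Eq. (40) the part $(1-P_1)I_{12}\xi$ contributes $\lesssim\varepsilon^{-3/4}$.

For the other part, $P_1^2$ is an average of translations and $\|\theta_{12}P_1\|^2\le C\varepsilon$. Thus

$$\|\theta_{12}e^{-itK}P_1^2\theta_{12}\|\le\min(C\varepsilon,d(2t)).$$

Splitting the $TT^\dagger$ integral at $t=\varepsilon^{-3/4}$ gives $\|P_1I_{12}P_1\|\le C\varepsilon^{1/4}$. Hence $\|P_1I_{12}\|\le C\varepsilon^{1/8}$, and Eq. (46) follows.

We now estimate the terms of Eq. (43). For $O=A$ or $O=B$,

$$\langle\xi,[A^\dagger O,\mathcal I]\xi\rangle=\langle A\xi,[O,\mathcal I]\xi\rangle-\langle[A,\mathcal I]\xi,O\xi\rangle,$$

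and $\|O\xi\|_{L^2}\lesssim1$. A commutator with $\mathcal I$ contains only those $I_{ij}$ that act on a created or annihilated particle. The contributions are as follows.

1. Equation (44) gives $\|[A,\mathcal I]\xi\|_{L^2}\lesssim\sigma^{-1/3}+\varepsilon^{1/3}$.
2. We have $\|[B_1,\mathcal I]\xi\|^2\le C\varepsilon^2\int dx\,\varphi^2\|[b_x,\mathcal I]\xi\|^2$. Use Eq. (46) for $\psi(x)$ and Eq. (45) for $e_x$. The $L^2$ norm in time is $\lesssim\varepsilon^{1/8}$.
3. The terms $[B_2,\mathcal I]$ and $[\mathcal R,\mathcal I]$ contribute $\lesssim\varepsilon^{1/2}$, by Eq. (37).
4. In a one body term of $\mathcal Q$, the operator $I$ stands next to $\varphi$ or $\Phi$. The same holds in a pair term when $I$ acts on the first argument, and the remaining kernel $\mathsf q\varphi L'^{\rm T}$ has norm $O(\varepsilon^2)$. When $I$ acts only on the second argument, the second bound in Eq. (45) applies because $L'\neq1$. Hence $|\langle\xi,[\mathcal Q,\mathcal I]\xi\rangle|\lesssim\varepsilon^2(\|\varphi_1I_{12}\xi\|+\varepsilon^{1/2})$, whose time integral is $\lesssim\varepsilon^{1/8}$.

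Together these bounds prove Eq. (42).

### D. Number of quasi particles

The powers of $M$ in Eq. (39) are too large for a Gronwall argument. Equation (42) allows us to remove them from the leading term.

Let $2\le n\le M$ and $g=(B\xi)_{n-2}$. Let $g'$ be $B^-\xi_{n-1}$ or $B^+\xi_{n-3}$. Both are regarded as functions of $n$ positions, with $(x,x')=(x_1,x_2)$. We show that

$$\Big|\int_0^tdt'\,\langle g',A\xi_n\rangle\Big|\le C\|g'\|_{L^2(0,t)}\|g\|_{L^2(0,t)}+CM^{C_0}\varepsilon^{1/120}.\tag{47}$$

We first verify that the colliding pair in $g'$ is isolated. Put $w_{ij}=\langle y_i-y_j\rangle^{-1}$. Then

$$\|w_{ij}g'\|_{L^2}\lesssim\varepsilon^{1/4}\qquad\text{for }(ij)\ne(12).\tag{48}$$

Up to permutations and powers of $M$, the function $|g'|$ is bounded by $\varepsilon v_{12}\varphi(x_1)$ times terms of the forms

$$|\xi_{n-1}(x_1,x_3,\dots)|,\qquad\|\Phi_{x_1}\|\,\|\xi_{n-1}(\cdot,x_3,\dots)\|,\qquad|\mathsf s(x_1,x_3)|\,|\xi_{n-3}(x_4,\dots)|.$$

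Multiply by $1^b_{ij}$. The index 2 may be replaced by 1 after enlarging $b$ by a constant. There are three cases for the $L^2$ norm in time.

- If both positions are arguments of $\xi$, Eqs. (40) and (41) give $\lesssim b\varepsilon$.
- If exactly one is, integrate Eq. (30) over a cylinder of volume $Cb^2/\varepsilon$. This again gives $\lesssim b\varepsilon$.
- If neither is, Eq. (31) and the bound on $\mathsf s-\Phi$ give $\lesssim b\varepsilon^{1/2}$.

Since $w_{ij}\le1^b_{ij}+1/b$, the choice $b=\varepsilon^{-1/4}$ proves Eq. (48).

Now put $c_n=\sqrt{n(n-1)}$, so that $A\xi_n=c_nv_{12}\xi_n$. The dynamic equation has the form

$$(i\partial_t-K-V_{12})\xi_n=c_n^{-1}v_{12}g+\sum_{(ij)\ne(12)}v_{ij}g_{ij}+\mathsf h,$$

with $\|g_{ij}\|_{L^2}\lesssim1$ and $\|\mathsf h\|_{L^2}\lesssim\varepsilon$. Since $\xi_n(0)=0$, we may extend every term by zero to negative times.

Let $\tau=\varepsilon^{-1/20}$ and define the retarded operators

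$$\mathcal G=(i\partial_t+i/\tau-K-V_{12})^{-1},\qquad\mathcal M=(1+\partial_t/\tau)^{-1}.$$

We may replace $A\xi_n$ by $\mathcal MA\xi_n$ in Eq. (47) with an error $\lesssim1/\tau$. This follows by writing $1-\mathcal M=\tau^{-1}\partial_t\mathcal M$ and integrating by parts, because $\|\dot g'\|_{L^2}\lesssim1$. The dynamic equation gives

$$\mathcal MA\xi_n=\mathcal Mv_{12}\mathcal Gv_{12}\,g+c_n\mathcal Mv_{12}\mathcal G\Big[\frac i\tau\xi_n+\sum_{(ij)\ne(12)}v_{ij}g_{ij}+\mathsf h\Big].$$

By Eq. (15) and causality, the first term yields the leading term of Eq. (47). The term with $\mathsf h$ has norm $\lesssim\tau\varepsilon$.

For the term with $\xi_n$ use $v\mathcal G=(1+v\mathcal Gv)v\mathcal G_0$, where $\mathcal G_0$ omits $V_{12}$. Here

$$\frac i\tau(\mathcal G_0\xi_n)(t)=\frac1\tau\int_0^\infty d\sigma\,e^{-\sigma/\tau}e^{-i\sigma K}\xi_n(t-\sigma).$$

Apply Eq. (42) for $1\le\sigma\le\varepsilon^{-2}$, and Eqs. (40) and (41) otherwise. The contribution is $\lesssim\tau^{-1/6}+\varepsilon^{1/16}$.

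For the other pairs, write $w=w_{ij}$ and use

$$w\,\mathcal G^\dagger w^{-1}=\mathcal G^\dagger+w\,\mathcal G^\dagger[K,w^{-1}]\mathcal G^\dagger .$$

The commutator is of first order with bounded coefficients. At frequency $E$ the norm is thus $\lesssim\tau^2\langle E\rangle^{1/2}$, and so $\|w\,\mathcal G^\dagger\mathcal M^\dagger w^{-1}\|\lesssim\tau^3$. Since $v_{ij}\le Cw_{ij}$, Eq. (48) bounds the pairing with $g'$ by $\lesssim\tau^3\varepsilon^{1/4}$. All errors are $\lesssim\varepsilon^{1/120}$, which proves Eq. (47).

Consider $\mathcal N_m(t)=\langle\xi,(\mathcal N+1)^m\xi\rangle$. The terms $A^\dagger B^\pm$ and their adjoints contribute to its derivative the pairings in Eq. (47), with coefficients at most $C_mn^{m-1}$. By Eq. (36), the leading term of Eq. (47) is at most

$$C\varepsilon^2n\int_0^tdt'\,\big(\|\xi_{n-1}\|^2+\|\xi_{n-3}\|^2\big),$$

up to an error $\lesssim\varepsilon^{1/2}$ from $B_2$. Equations (36), (37) and (39) control the contributions of $\mathcal Q$, $\mathcal R$ and $A^\dagger B_2$. Hence

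$$\mathcal N_m(t)\le1+C_m\varepsilon^2\int_0^tdt'\,\mathcal N_m(t')+C_mM^{m+C_0}\varepsilon^{1/120}.$$

Gronwall's inequality gives

$$\sup_{0\le t\le t_*}\mathcal N_m(t)\le C_m\qquad\text{if }\gamma(m+C_0)\le\tfrac1{120}.\tag{49}$$

### E. Removing the truncation

Let $\xi_{\rm top}$ be the part of $\xi$ with $n>M-4$. Equation (49) gives $\|\xi_{\rm top}\|\le C_mM^{-m/2}$. The two evolutions satisfy

$$\frac d{dt}\langle\xi^{\rm ex},\xi\rangle=i\big\langle(1-\Pi)\xi^{\rm ex},\big(\tfrac12A^\dagger B+\mathcal Q+\mathcal R\big)\xi_{\rm top}\big\rangle .$$

The time integral of the terms with $\mathcal Q+\mathcal R$ is $\lesssim M^{-m/2}$.

In the remaining term, replace the indicator of $[0,t]$ by a Lipschitz cutoff with ramps of unit length. The error is $\lesssim\varepsilon$. The cut off function $B\xi_{\rm top}$ has $L^2$ norm $\lesssim M^{-m/2}$ and $H^1$ norm $\lesssim1$. Its $H^{1/2}$ norm is therefore $\lesssim M^{-m/4}$. The second bound in Eq. (39) gives

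$$\|\xi^{\rm ex}-\xi\|^2\le C_mM^{C_0}(M^{-m/4}+\varepsilon).\tag{50}$$

The exponent $C_0$ depends on neither $m$ nor $\gamma$. We first choose $m\ge4C_0+4$, and then $\gamma$ as required in Eq. (49). The right hand side of Eq. (50) is then at most $C/M$.

Thus $\Xi=U\xi+O(M^{-1/2})$ up to a phase. Equations (32) and (33) allow us to replace $U$ by $U(\Psi^{(1)},\Phi^{(1)})$. Absorbing the phases in $\xi$ proves Eq. (7) with $c=\gamma/2$.

## VI. Condensate loss and the scattering halo

Let $J$ be a one body operator of norm one. Normal ordering gives

$$U^\dagger\Big(\int\psi^\dagger J\psi\Big)U=\langle\Psi,J\Psi\rangle+{\rm Tr}(J\mathsf s\mathsf s^\dagger)+\mathcal J,\qquad\|\mathcal J\xi\|\le C\varepsilon^{-1/2}\|(\mathcal N+1)\xi\|.$$

The choice $J=1$ shows that $\|\mathcal NU\xi\|\le C/\varepsilon$. Number conservation gives the same bound for $\Xi$.

Replacing $\Xi$ by $U\xi$ therefore changes the one body density matrix by $O(\varepsilon^{c-1})$ in trace norm, and $\langle\psi\rangle$ by $O(\varepsilon^{c-1/2})$ in norm. In the state $U\xi$ we have $\|\langle\psi\rangle-\Psi\|\le C$. Equation (31) gives ${\rm Tr}|\mathsf s\mathsf s^\dagger-\Phi\Phi^\dagger|\le C$. Together with Eq. (32) these bounds prove Eq. (9).

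It remains to find the momentum distribution of $\Phi\Phi^\dagger$. Let $J$ be either the constant one or a real function with a smooth, compactly supported Fourier transform. Since $J$ commutes with $K$,

$$\frac d{dt}\langle\Phi,J_1\Phi\rangle=2\,{\rm Im}\langle\Phi,J_1S\rangle .$$

The function $J_1S$ is supported at bounded $|r|$. We may therefore insert Eq. (27), with a larger cutoff $\theta$, and take the envelopes outside the convolution. The integrated error is $O(\log\varepsilon^{-1})$, whereas the main term is of order $1/\varepsilon$.

Terms with different total momenta oscillate in $X_z$ and are negligible. The terms with $\mu=\nu$ have no imaginary part, because $R(0)$ is real in momentum space.

The remaining term contains $j_s=V(\phi_k+\phi_{-k})$. By Eq. (2) its Fourier transform equals $-8\pi f_s(\vartheta)$ at $p=k\mathbf n$. It contributes $\int dx\,|\Psi_+\Psi_-|^2$ times

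$$2\int\frac{dp}{(2\pi)^3}\,J(p)\,|\hat\jmath_s(p)|^2\,\pi\delta(2p^2-2k^2)=4k\int d\mathbf n\,J(k\mathbf n)|f_s(\vartheta)|^2 .$$

Integration in time, together with Eqs. (4) and (9), gives Eq. (10) for these $J$. They include the constant and are dense among the continuous functions vanishing at infinity. Since $\Gamma\ge0$, Eq. (10) extends to all bounded continuous $J$.

The optical theorem reads $8\pi\,{\rm Im}f_s(0)=k\int d\mathbf n\,|f_s|^2$. For $J=1$, Eq. (10) therefore agrees with the number of atoms removed by the complex coupling in Eq. (3).

## VII. Conclusions

We have proved that the first order cumulant approach of Köhler and Burnett, and its Markov limit, describe the exact dynamics of two colliding condensates in the Gross Pitaevskii limit, with errors that decrease as a power of the number of atoms. No cumulant is neglected in the proof, and the scattering amplitude is expanded neither in the potential nor in the momentum.

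The approach remains valid when the non condensed fraction is of order one. The reason is that the scattered atoms escape: by Eq. (31), the pair function holds only a bounded number of them inside the cloud at any time. The first order truncation leaves $\Gamma$ frozen, whereas Eq. (9) shows that $\Gamma$ becomes macroscopic and is given by the formula proposed in Ref. [5].

The proof assumes a monotone repulsive potential and a coherent initial state, and it covers the times for which the envelopes stay bounded. The exponent $c$ is small and has not been optimized. The periodic direction is what allows a finite loss to build up in this limit. A single passage through an optically thick cloud requires a different scaling and is not covered here.
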